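# Asymptotic laws for the length spectra of all orientable arithmetic hyperbolic three-orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every orientable arithmetic hyperbolic three-orbifold, the number of distinct lengths of closed geodesics up to $l$ is shown to be asymptotic to an explicit positive multiple of $\mathrm e^l$. This determines the growth of the mean multiplicities unconditionally. The group may be cocompact, and it need be neither a congruence group nor derived from a quaternion algebra. The main step is a local-global principle: almost every length of the congruence closure is already a length of the group itself. Marklof's conjecture on gaps is settled as well. The gaps have a density, but they can make up an arbitrarily large proportion of the candidate traces. The same method applies to arithmetic Fuchsian groups.

## I Introduction

Selberg's trace formula [1] ties the eigenvalues of the Laplace-Beltrami operator on a hyperbolic orbifold to the lengths of its closed geodesics. In three dimensions the number of closed geodesics up to length $l$ obeys the prime geodesic theorem [2, 3],

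$$\mathcal N(l)\sim \frac{\mathrm e^{2l}}{2l},\qquad l\to\infty. \tag{1}$$

On an arithmetic orbifold these geodesics share far fewer lengths, and the resulting multiplicities are held responsible for the anomalous level statistics of arithmetic quantum systems [4]. To find the mean multiplicity $\langle g(l)\rangle$ one has to know the number $\mathcal N^r(l)$ of *distinct* lengths up to $l$.

Marklof [5] studied the norm one group of a quaternion order over a field $K$ of degree $d$. Assuming that its set of traces is invariant under complex conjugation, he proved

$$\mathcal N^r(l)=\frac{2^{2d-5}\pi}{|D_{\mathfrak a}|^{1/2}}\,\mathrm e^l-\frac14\,\mathcal G(\mathrm e^l)+O(\mathrm e^{l(1-1/d)}). \tag{2}$$

Here $D_{\mathfrak a}$ is the discriminant of the trace ideal $\mathfrak a$ of the order. The function $\mathcal G$ counts the *gaps*: those elements of $\mathfrak a$, with all real conjugates in $[-2,2]$, which are not traces of the group. He obtained unconditional laws for the Bianchi groups and some of their congruence subgroups. In general he conjectured $\mathcal G(x)=\kappa x+o(x)$ with $\kappa$ small, and perhaps zero. This conjecture is a hypothesis in [6], and the cocompact case is still described as conditional in [7, 8]. For arbitrary arithmetic groups, [5] gives only $\mathcal N^r(l)=O(\mathrm e^l)$.

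We prove that for **every** arithmetic Kleinian group $\Gamma$

$$\mathcal N^r(l)\sim\frac{\mathrm e^l}{c},\qquad \langle g(l)\rangle\sim c\,\frac{\mathrm e^l}{l},\qquad c=\frac{|D_K|^{1/2}}{2^{2d-4}\,\pi\,\delta^r(\Gamma)}, \tag{3}$$

where $\delta^r(\Gamma)>0$ is an explicit adelic volume (theorem 5). It depends only on the congruence closure of $\Gamma$. For congruence groups the remainder is as good as in (2).

The congruence case rests on classical embedding theory for quaternion algebras. The difficulty lies with non-congruence groups, where membership cannot be decided locally. The closest earlier work is that of Kontorovich and Zhang [9]. They conjecture that almost every locally admissible number is a trace. Using parabolic elements and the circle method, they prove this with a power saving for punctured Zariski dense covers of the modular surface, including covers of infinite area. Our theorem 3 and its two-dimensional version establish their conjecture for all lattices derived from quaternion algebras, with the necessary inequalities at the real places included in the definition of admissibility. No parabolic elements are needed.

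Our method uses the invariance of the trace under conjugation by the commensurator. In section IV we show that a non-congruence character has infinitely many mutually orthogonal Hecke translates, all of which have asymptotically the same correlation with a given function of the trace. That correlation must therefore vanish. The idea of separating Hecke translates by an amalgam and the congruence subgroup property comes from the work of Serre, Thompson and Berger on Atkin's conjecture [10, 11]; see also [12, 13].

Sections II and III contain preliminaries. Complex lengths are counted in section V and real lengths in section VI. Section VII treats the gaps and gives examples, and section VIII deals with two-orbifolds. We do not obtain a rate of convergence for non-congruence groups, and for non-orientable orbifolds we obtain only the order of magnitude.

## II Closed geodesics and orbit counting

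Let $\Gamma\subset\mathrm{PSL}(2,\mathbb C)=\mathrm{PGL}(2,\mathbb C)$ be a lattice acting on the upper half space $\mathfrak H_3$. A matrix of trace $t$ and determinant $n$ is called *hyperbolic* if $t^2/n\notin[0,4]$; this includes the loxodromic case. Its complex length $\ell=l+\mathrm i\phi$, with $l>0$ and $\phi$ taken modulo $2\pi$, is determined by

$$t^2/n=2+2\cosh\ell. \tag{4}$$

Let $\mathcal N^c(l)$ and $\mathcal N^r(l)$ be the numbers of distinct complex and real lengths of the hyperbolic elements of $\Gamma$ whose real length is at most $l$. The real length is at most $l$ exactly when $t/\sqrt n$ lies in the ellipse with semi-axes $2\cosh(l/2)$ and $2\sinh(l/2)$. This ellipse lies between the circles of squared radii $\mathrm e^l-3$ and $\mathrm e^l+3$.

For fixed $z,z'\in\mathfrak H_3$ one has the orbit count [14]

$$\#\{\gamma\in\Gamma\mid \operatorname{dist}(z,\gamma z')\le R\}\sim\frac{\pi\,\mathrm e^{2R}}{2\operatorname{Vol}(\Gamma\backslash\mathfrak H_3)},\qquad R\to\infty. \tag{5}$$

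We also need a bound that is uniform in the cusps.

**Lemma 1** *The number of hyperbolic $\gamma\in\Gamma$ with $\operatorname{dist}(z,\gamma z)\le R$ is $O(\mathrm e^{2R})$, uniformly in $z\in\mathfrak H_3$.*

PROOF: Remove an invariant family of disjoint open horoballs so that $\Gamma$ acts cocompactly on the rest. For $z$ in the rest, comparison of volumes gives the bound, even if all elements of $\Gamma$ are counted.

Let $z$ lie at depth $r$ in a horoball $B$, and let $z_0$ be the nearest point of $\partial B$. The stabilizer $\Gamma_B$ acts on $\partial B$ as a crystallographic group. Every $\sigma\in\Gamma_B$ satisfies $r+k\le\operatorname{dist}(z,\sigma z_0)<r+k+1$ for some integer $k\ge0$, and each $k$ belongs to $O(\mathrm e^{2r+k})$ elements.

If $\gamma$ is hyperbolic, then $\gamma B\ne B$. The segment from $z$ to $\gamma z$ leaves $B$ within bounded distance of some $\sigma z_0$, and it enters $\gamma B$ within bounded distance of some $\gamma\sigma'z_0$, where $\sigma,\sigma'\in\Gamma_B$. Hence

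$$\operatorname{dist}(z_0,\sigma^{-1}\gamma\sigma'z_0)\le R-2r-k-k'+O(1).$$

The number of $\gamma$ is therefore $\ll\sum_{k,k'\ge0}\mathrm e^{4r+k+k'}\mathrm e^{2(R-2r-k-k')}\ll\mathrm e^{2R}$. $\square$

## III Arithmetic three-orbifolds and their congruence closures

Standard facts on quaternion algebras may be found in [15]. Let $K\subset\mathbb C$ be a non-real number field of degree $d$ with exactly one complex place. We denote its real embeddings by $\phi_3,\dots,\phi_d$, its ring of integers by $\mathfrak o$, its discriminant by $D_K$, and the absolute norm by $\mathrm N$. Let $A\subset \mathrm M(2,\mathbb C)$ be a quaternion algebra over $K$ that is ramified at all real places, with reduced trace $\operatorname{tr}$ and reduced norm $\operatorname{nr}$. Let $\mathcal O$ be a maximal order. A superscript $1$ indicates elements of norm one.

Up to conjugation, an arithmetic Kleinian group is a group $\Gamma$ commensurable with some $\mathcal O^1/\{\pm1\}$. It lies in the commensurator $A^\times/K^\times$. For $n\in K^\times$ put

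$$\Gamma_n=\{\gamma\in A^\times\mid \operatorname{nr}\gamma=n,\ \gamma K^\times\in\Gamma\}.$$

Then $\Gamma_1$ is commensurable with $\mathcal O^1$, and $\Gamma_n=\alpha\Gamma_1=\Gamma_1\alpha$ for every $\alpha\in\Gamma_n$. The set $\Gamma_n$ is non-empty for only finitely many classes $n\in K^\times/K^{\times2}$. Sums over $n$ run over representatives of the square classes, chosen in $\mathfrak o$. Since a power of each element of $\Gamma$ comes from $\mathcal O^1$, the number $t^2/n$ in (4) is integral. Thus $\operatorname{tr}\Gamma_n\subset\mathfrak o$.

The letters $v,w$ denote primes of $K$, and a hat denotes finite adeles, as in $\hat K$, $\hat{\mathfrak o}$, $\hat A$. By strong approximation $A^1$ is dense in $\hat A^1$. Moreover $\operatorname{nr}A^\times$ is the group $K_+$ of elements positive at the ramified real places. So for every compact open subgroup $V\subset\hat A^\times$,

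$$A^\times V=VA^\times=\{b\in\hat A^\times\mid\operatorname{nr}b\in K_+\operatorname{nr}V\}, \tag{6}$$

which is a normal subgroup of finite index.

Let $Y_n$ be the closure of $\Gamma_n$ in $\hat A^\times$. Then $Y_1$ is a compact open subgroup of $\hat A^1$, and every non-empty $Y_n$ is a coset of it. By compactness, such a coset is stable under conjugation by some compact open subgroup of $\hat A^\times$.

The images of the sets $\Gamma_n^*=A\cap Y_n$ form a lattice $\Gamma^*\supset\Gamma$, the *congruence closure*. We call $\Gamma$ a *congruence group* if $\Gamma^*=\Gamma$. The norm one group of any order is an example.

Let $\mu$ be the Haar measure on $\hat K$ with $\mu(\hat{\mathfrak o})=1$, and define

$$T_n=\operatorname{tr}Y_n,\qquad \delta(\Gamma)=\sum_n|\mathrm Nn|^{1/2}\mu(T_n). \tag{7}$$

This does not depend on the representatives, and $\delta(\Gamma)=\delta(\Gamma^*)$.

We shall use the congruence subgroup property over semi-local rings.

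**Theorem 1** [16, theorem 4.3] *Let $S$ be a finite set of primes containing those ramified in $A$. Every subgroup of finite index in*

$$\Lambda_S=\{\gamma\in A^1\mid\gamma\in\mathcal O_v\text{ for all }v\in S\}$$

*contains all elements of $\Lambda_S$ that are sufficiently close to $1$ at the primes of $S$.*

The statement in [16] assumes the Margulis-Platonov conjecture, which is a theorem for the groups $A^1$ [17, chapter 9]. A more general result is in [18].

## IV Conjugation and the congruence kernel

Following Serre [19], give $A^\times$ the topology in which the subgroups of finite index in $\mathcal O^1$ form a basis of neighbourhoods of $1$. Its completion $\widetilde G$ is locally compact and contains the profinite completion of $\mathcal O^1$ as an open subgroup. For $g\in A^\times$ the lattices $\mathcal O^1$ and $g\mathcal O^1g^{-1}$ have equal covolume, so their intersection has the same index in both. Hence $\widetilde G$ is unimodular.

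The inclusion of $A^\times$ extends to a continuous homomorphism $p:\widetilde G\to\hat A^\times$. Its kernel $C$ is the *congruence kernel*. It is compact, and $p^{-1}(\hat A^1)/C\simeq\hat A^1$.

Fix a compact open subgroup $N\subset p^{-1}(\hat A^1)$ normalized by $C$. Put $U=p(N)$ and $\widetilde U=NC=p^{-1}(U)$. For a sufficiently large finite set $S$ containing the ramified primes,

$$U=U_S\times\prod_{v\notin S}U_v,\qquad U_v=\mathrm{SL}(2,\mathfrak o_v)\subset G_v=\mathrm{SL}(2,K_v).$$

Let $\rho$ be a non-trivial irreducible complex representation of the finite group $\widetilde U/N$. Since $C$ maps onto this group, $\rho|_C$ is also irreducible and non-trivial. We call $\rho$ *extendable at* $v\notin S$ if its restriction to $p^{-1}(U_v)$ extends to a representation $\rho_v$ of the abstract group $p^{-1}(G_v)$.

**Lemma 2** *There are infinitely many primes at which $\rho$ is not extendable.*

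PROOF: Suppose not. Enlarge $S$ so that $\rho$ is extendable at all the remaining primes $v_1,v_2,\dots$

*Step 1.* We extend $\rho$ successively to the groups $H_k=p^{-1}(UG_{v_1}\cdots G_{v_k})$. Suppose it is defined on $H_{k-1}$, and let $v=v_k$. For $y\in H_{k-1}$ the representations

$$x\mapsto\rho_v(yxy^{-1}),\qquad x\mapsto\rho(y)\rho_v(x)\rho(y)^{-1}$$

of $p^{-1}(G_v)$ agree on the normal subgroup $C$, where they are irreducible. By Schur's lemma they differ by a character of $G_v$. As $G_v$ is perfect, they are equal. Also $\rho=\rho_v$ on $H_{k-1}\cap p^{-1}(G_v)=p^{-1}(U_v)$. So $yx\mapsto\rho(y)\rho_v(x)$ is a well defined representation of $H_k$.

*Step 2.* Now $\rho$ is defined on $H=\bigcup H_k$. Its kernel contains $N$, hence is open and closed. The group $p(\ker\rho)$ is normal in $p(H)$ and contains $U$. For $v\notin S$ it therefore contains the normal closure of $U_v$, which is $G_v$. Thus $H=C\ker\rho$, and $\rho(H)=\rho(C)$ is finite.

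It follows that $\Lambda_S\cap\ker\rho$ has finite index in $\Lambda_S$. By theorem 1 it contains a principal congruence subgroup of $\mathcal O^1$. The closure of such a subgroup in $\widetilde G$ contains $C$. So $\rho|_C$ is trivial, a contradiction. $\square$

**Theorem 2** *Let $N$ be as above, and let $\alpha\in A^\times$ normalize $N$. If $f$ is a bounded Borel function on $\widetilde G$ that is invariant under conjugation, then $f$ has the same mean value on $\alpha N$ as on $\alpha NC$.*

PROOF: Give $\widetilde U$ volume one, and put $\Omega=\alpha\widetilde U$. For $\rho$ as above, define $\psi(\alpha y)=\operatorname{tr}\rho(y)$ for $y\in\widetilde U$, and $\psi=0$ outside $\Omega$. Expanding the indicator function of $N$ in the characters of $\widetilde U/N$, we see that it suffices to prove $\int\psi f=0$ for each non-trivial $\rho$.

*Step 1: the translates.* Enlarge $S$ so that $\alpha\in\mathrm{GL}(2,\mathfrak o_v)$ for $v\notin S$. Choose a compact open subgroup $V=V_S\times\prod_{v\notin S}\mathrm{GL}(2,\mathfrak o_v)$ of $\hat A^\times$ that stabilizes $U$ and $\alpha U$ under conjugation.

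Let $o_v$ be the vertex fixed by $U_v$ in the tree of $G_v$. Choose $a_v\in\mathrm{GL}(2,K_v)\subset\hat A^\times$ moving $o_v$ to a neighbour. By lemma 2 and (6), there are distinct primes $v_1,w_1,v_2,w_2,\dots$ at which $\rho$ is not extendable and whose elements $a_v$ all lie in one coset of $A^\times V$. Pick

$$g_i\in A^\times\cap a_{v_i}a_{w_i}^{-1}V,$$

and set

$$D_i=\widetilde Ug_i\widetilde U,\qquad \psi_i(x)=1_\Omega(x)\int_{D_i}\psi(hxh^{-1})\,dh.$$

Since $f$ and the Haar measure are invariant under conjugation,

$$\int\psi_if=\int_\Omega\psi f\,\nu_i,\qquad \nu_i(x)=\operatorname{Vol}\{h\in D_i\mid h^{-1}xh\in\Omega\}. \tag{8}$$

*Step 2: the weights.* The map $h\mapsto(ho_{v_i},ho_{w_i})$ identifies $D_i/\widetilde U$ with the set of pairs of neighbours of $o_{v_i}$ and $o_{w_i}$. Away from $v_i,w_i$, conjugation by $h$ preserves $\alpha U$; here we use that $\alpha$ normalizes $U$. So for $x\in\Omega$ we have $h^{-1}xh\in\Omega$ exactly when $x$ fixes both of these neighbours. Therefore

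$$\nu_i=F_{v_i}F_{w_i},$$

where $F_v(x)$ is the number of neighbours of $o_v$ fixed by $x$. The same count for $h^{-1}$ gives $|\psi_i|\le(\dim\rho)\,\nu_i$.

As $x$ ranges over $\Omega$, its components at the primes $v\notin S$ are independent and uniformly distributed on $\alpha U_v$. The group $U_v$ is doubly transitive on the neighbours of $o_v$, so $F_v$ has mean $1$ and mean square $2$. Hence the functions $\nu_i-1$ are orthogonal in $L^2(\Omega)$, with squared norm $3$. Bessel's inequality and (8) give

$$\int\psi_if\longrightarrow\int\psi f,\qquad\text{while}\qquad\|\psi_i\|_2\le2\dim\rho. \tag{9}$$

*Step 3: orthogonality.* Let $i\ne j$, $h\in D_i$, $h'\in D_j$ and $v=v_i$. The groups $P=p^{-1}(U_v)$ and $P'=h^{-1}Ph$ are the stabilizers in $p^{-1}(G_v)$ of two adjacent vertices. With $I=P\cap P'$ we thus have [20, I.4 and II.1]

$$p^{-1}(G_v)=P*_IP'.$$

The element $h'$ normalizes $P$. Consider the representation $y\mapsto\rho(h'yh'^{-1})$ of $P$ and the representation $y\mapsto\rho(hyh^{-1})$ of $P'$. Both are irreducible on $I\supset C$. If they were equivalent on $I$, the first would extend to the amalgam. Conjugating back by $h'$, we would find $\rho$ extendable at $v$. So they are inequivalent on $I$.

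The set $\Omega\cap h^{-1}\Omega h\cap h'^{-1}\Omega h'$ is invariant under right multiplication by $I$. For $x$ in this set, $\psi(hxyh^{-1})$ and $\psi(h'xyh'^{-1})$ are, as functions of $y\in I$, matrix coefficients of these two representations. By Schur orthogonality on the compact group $I$,

$$\int_\Omega\psi(hxh^{-1})\,\overline{\psi(h'xh'^{-1})}\,dx=0.$$

Integrating over $h$ and $h'$ shows that $\psi_i$ and $\psi_j$ are orthogonal. Their norms are bounded, so $\int\psi_if\to0$. Together with (9) this proves the theorem. $\square$

**Corollary 1** *Let $E_n=\{\gamma\in\Gamma_n^*\mid\operatorname{tr}\gamma\notin\operatorname{tr}\Gamma_n\}$. For every $z\in\mathfrak H_3$,*

$$\#\{\gamma\in E_n\mid\operatorname{dist}(z,\gamma z)\le R\}=o(\mathrm e^{2R}).$$

PROOF: Let $X$ be the closure in $\widetilde G$ of the union of all $A^\times$-conjugates of $E_n$. It is invariant under conjugation by $\widetilde G$. The closure $\widetilde\Gamma_n$ of $\Gamma_n$ is open and meets $A^\times$ in $\Gamma_n$. Conjugation preserves traces, so $X\cap\widetilde\Gamma_n=\emptyset$.

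Put $N=\bigcap_{c\in C}c\,\widetilde\Gamma_1c^{-1}$. As $C$ is compact, this is a finite intersection. It is normalized by $C$ and by each $\alpha\in\Gamma_n$, and $\widetilde\Gamma_n$ is a finite union of cosets $\alpha N$ with $\alpha\in\Gamma_n$. By theorem 2, applied to $f=1_X$, the set $X$ meets $\widetilde\Gamma_nC=p^{-1}(Y_n)$ in a compact null set.

Hence for every $\epsilon>0$ there is a subgroup $\Delta$ of finite index in $\Gamma_1^*$ such that at most $\epsilon[\Gamma_1^*:\Delta]$ cosets of $\Delta$ cover $E_n$. Apply (5) to each of these cosets and let $\epsilon\to0$. $\square$

## V Counting distinct complex lengths

Fix $n\in\mathfrak o\cap K_+$. Implied constants may depend on $\Gamma$ and $n$. Put

$$Z(x)=\{t\in\mathfrak o\mid t^2\ne4n,\ |t|^2\le|n|x,\ \phi_j(t)^2<4\phi_j(n)\text{ for }j=3,\dots,d\}.$$

Every $t\in\operatorname{tr}\Gamma_n$ with $t^2\neq4n$ satisfies the conditions at the real places, since $A$ is ramified there. The elements of $Z(x)\cap T_n$ are called *admissible*.

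Uniformly in the ideal $\mathfrak m$ and in the residue class,

$$\#\{t\in Z(x)\mid t\equiv a\bmod\mathfrak m\}=\frac{c_nx}{\mathrm N\mathfrak m}+O\Big(\Big(\frac{x}{\mathrm N\mathfrak m}\Big)^{1-1/d}+1\Big),\qquad c_n=\frac{2^{2d-3}\pi|\mathrm Nn|^{1/2}}{|D_K|^{1/2}}. \tag{10}$$

To see this, divide the complex coordinate of $\mathbb C\times\mathbb R^{d-2}$ by $\sqrt x$. The region becomes a fixed cylinder of volume $4^{d-2}\pi|\mathrm Nn|^{1/2}$, and $\mathfrak m$ becomes a lattice of covolume $|D_K|^{1/2}\mathrm N\mathfrak m/(2x)$. Non-zero elements of $\mathfrak m$ have norm at least $\mathrm N\mathfrak m$, so the shortest vector is $\gg(\mathrm N\mathfrak m/x)^{1/d}$. By Minkowski's second theorem there is a fundamental cell of diameter $\ll(\mathrm N\mathfrak m/x)^{1/d}$, and (10) follows.

Call a set $T\subset\hat{\mathfrak o}$ *tame* if there are a finite set of primes $S$ and an integer $k\ge1$ with the following property. Whenever $t\in T$ and $t_v^2\ne4n$ for all $v\in S$, the set $T$ contains the whole class of $t$ modulo

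$$\mathfrak m(t)=\prod_{v\in S}v^{\,k+\operatorname{ord}_v(t^2-4n)}.$$

Finite unions of tame sets are tame.

**Lemma 3** *The set $T_n$ is tame, and $\delta(\Gamma)>0$. For every tame set $T$,*

$$\#(Z(x)\cap T)=c_n\,\mu(T)\,x+O(x^{1-1/d}).$$

PROOF: Suppose $Y_n\neq\emptyset$. For large $S$ it is the product of a set $Y_S$ and of the sets $\{y\in \mathrm M(2,\mathfrak o_v)\mid\det y=n\}$, $v\notin S$. On the latter every integral trace occurs. Let $y\in Y_n$ have trace $t$, with $t_v^2\ne 4n$ on $S$, and let $t'\equiv t\bmod\mathfrak m(t)$. For $v\in S$ the quotient $(t_v'^2-4n)/(t_v^2-4n)$ is $1$ modulo $v^k$. If $k$ is large, it equals $\lambda_v^2$ with $\lambda_v$ close to $1$. Then

$$y_v'=t_v'/2+\lambda_v(y_v-t_v/2)$$

has trace $t_v'$ and norm $n$, and is uniformly close to $y_v$. Since $Y_S$ is compact and open among the elements of norm $n$, we get $(y'_v)\in Y_S$. So $T_n$ is tame. In particular $T_1$ has interior points, whence $\delta(\Gamma)>0$.

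The classes $t\bmod\mathfrak m(t)$ are disjoint, and they cover $Z(x)$ and almost all of $\hat{\mathfrak o}$. Each modulus belongs to $O(1)$ classes, because $t^2-4n$ is a separable polynomial. Only classes with $\mathrm N\mathfrak m\ll x^2$ can meet $Z(x)$. There are $O((\log x)^{\#S})$ of these, and the others have total measure $O(1/x)$. Now sum (10) over those contained in $T$, noting that $\sum\mathrm N\mathfrak m^{-(1-1/d)}$ converges over the ideals supported on $S$. $\square$

For $t\in Z(x)$ let $L_t=K(\sqrt{t^2-4n})$.

**Lemma 4** *The number of $t\in Z(x)$ with $L_t=L$ is $O(\log x)$, uniformly in the field $L$.*

PROOF: Write $t=\lambda+n/\lambda$ with $\lambda\in L$. Then $\lambda$ is an integer of $L$ dividing $n$, so it generates one of $O(1)$ ideals. Also $\log|\lambda|=O(\log x)$. Its conjugates above $\phi_j$ have modulus $\phi_j(n)^{1/2}$, and the others have modulus $|\lambda|$ or $|n/\lambda|$.

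Suppose two such numbers generate the same ideal and $1\le|\lambda'/\lambda|\le2$. Then $\lambda'/\lambda$ is an algebraic integer of degree at most $2d$ with all conjugates bounded by $2$. There are only $O(1)$ such integers. $\square$

From now on let $V\subset\hat{\mathcal O}^\times$ be a compact open subgroup that stabilizes $Y_n$ under conjugation. The next lemma is the classical selectivity argument, compare [21].

**Lemma 5** *All but $O(\log x)$ admissible $t\in Z(x)$ lie in $\operatorname{tr}\Gamma_n^*$.*

PROOF: Let $F/K$ be the class field with group $\hat K^\times/K_+\operatorname{nr}V$. By lemma 4 we may assume that $L=L_t$ is not contained in $F$. Take $y\in Y_n$ of trace $t$. The existence of $y$ and the inequalities defining $Z(x)$ show that no place ramified in $A$ splits in $L$. So there is $\gamma_0\in A$ with trace $t$ and norm $n$, and we identify $L$ with $K[\gamma_0]$.

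The elements $y_v$ and $\gamma_0$ are conjugate at every prime. At almost every prime both are $\mathrm{GL}(2,\mathfrak o_v)$-conjugate to the companion matrix. Thus $y=b\gamma_0b^{-1}$ with $b\in\hat A^\times$.

Since $L\cap F=K$, the norms from $\hat L^\times$ map onto $\operatorname{Gal}(F/K)$. By (6) we can write $b=b_1gb_2$ with $b_1\in V$, $g\in A^\times$ and $b_2\in\hat L^\times$. Then $g\gamma_0g^{-1}=b_1^{-1}yb_1$ lies in $A\cap Y_n=\Gamma_n^*$. $\square$

Corollary 1 says that few *elements* of $\Gamma_n^*$ have a trace missing from $\Gamma_n$. To deduce that few *traces* are missing, we must show that most traces belong to many elements. This is a question about the class number $h_L$ and the regulator $R_L$. Bounds for $L$-values outside an exceptional set play a similar role in [9].

**Lemma 6** *For every $\epsilon>0$ there is $c_\epsilon>0$ such that, for large $x$, all but $\epsilon x$ elements $t\in Z(x)$ satisfy $L_t\ne K$ and $h_{L_t}R_{L_t}\ge c_\epsilon x$.*

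PROOF: It is enough to discard $O(\epsilon x)$ values of $t$. By lemma 4 we may assume $L=L_t\ne K$. By the class number formula it suffices to show $|D_L|\gg_\epsilon x^2$ and $\operatorname{Res}_{s=1}\zeta_L\gg_\epsilon1$.

*Step 1: the discriminant.* Write $(t^2-4n)=\mathfrak f^2\mathfrak d$, where $\mathfrak d$ is the relative discriminant of $L/K$. After the rescaling used for (10), the points of $Z(x)$ equidistribute in the cylinder. There $|\mathrm N(t^2-4n)|/x^2$ converges uniformly to a continuous function whose zeros form a null set. So we may assume $|\mathrm N(t^2-4n)|\gg_\epsilon x^2$.

For $v\nmid2n$, the condition $v^2\mid t^2-4n$ defines at most two classes modulo $v^2$, and it forces $\mathrm Nv\ll x$. By (10), the number of $t$ for which $\mathfrak f$ has a prime factor of norm greater than a large constant $Q$ is

$$\ll\sum_{Q<\mathrm Nv\ll x}\Big(\frac{x}{\mathrm Nv^2}+1\Big)\ll\frac xQ+\frac{x}{\log x}.$$

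For each of the finitely many remaining primes, the density of the $t$ with $v^k\mid t^2-4n$ tends to zero as $k\to\infty$. So we may assume $\mathrm N\mathfrak f\ll_\epsilon1$. Then $|D_L|=D_K^2\,\mathrm N\mathfrak d\gg_\epsilon x^2$.

*Step 2: zeros near one.* By [22, lemma 3], the zeta function of a number field $M\neq\mathbb Q$ has at most one zero, counted with multiplicity, within distance $(4\log|D_M|)^{-1}$ of $1$. Let $\chi,\chi'$ be the quadratic characters of two distinct fields $L,L'$ of our family. Their compositum $M$ has $\log|D_M|\ll\log x$ and

$$\zeta_M(s)=\zeta_K(s)\,\mathsf L(s,\chi)\,\mathsf L(s,\chi')\,\mathsf L(s,\chi\chi').$$

So for a suitable $c'>0$ and large $x$, at most one field of the family has a zero of $\zeta_L$ within $c'/\log x$ of $1$. We discard this field by lemma 4.

For $1<s\le2$ the Hadamard product gives

$$\frac{\zeta_L'}{\zeta_L}(s)+\frac1{s-1}=\sum_\omega\operatorname{Re}\frac1{s-\omega}-\frac12\log|D_L|+O(1), \tag{11}$$

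where $\omega$ runs over the non-trivial zeros. At $s_0=1+1/\log x$ the sum is $O(\log x)$, because its terms are positive and $\zeta_L'/\zeta_L<0$. For $1<s\le s_0$ we have $|s_0-\omega|\ll|s-\omega|$, so each term at $s$ is bounded by a constant times the term at $s_0$. Integrating (11) from $1$ to $s_0$ yields

$$\operatorname{Res}_{s=1}\zeta_L\gg(s_0-1)\zeta_L(s_0)\gg \mathsf L(s_0,\chi).$$

*Step 3: a short Euler product.* Put $y=x^{1/(2d)}$. Mertens' estimates and $\mathrm N\mathfrak f\ll_\epsilon1$ give

$$\log \mathsf L(s_0,\chi)=\Sigma(t)+O_\epsilon(1),\qquad \Sigma(t)=\sum_{\mathrm Nv\le y,\ v\nmid2n}\frac1{\mathrm Nv}\Big(\frac{t^2-4n}{v}\Big).$$

The quadratic symbol sums to $-1$ over $t\bmod v$. Expanding the square and using (10) with $\mathfrak m=vw$, we find

$$\sum_{t\in Z(x)}\Sigma(t)^2\ll x\sum_v\mathrm Nv^{-2}+x\Big(\sum_v\mathrm Nv^{-2}\Big)^2+y^2x^{1-1/d}\ll x.$$

Hence $|\Sigma(t)|\le\epsilon^{-1/2}$ with $O(\epsilon x)$ exceptions. $\square$

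**Theorem 3** *Let $\Gamma$ be an arithmetic Kleinian group. All but $o(x)$ admissible $t\in Z(x)$ lie in $\operatorname{tr}\Gamma_n$. For a congruence group there are only $O(\log x)$ exceptions.*

PROOF: By lemma 5 we need only show that $Z(x)\cap\operatorname{tr}E_n$ has $o(x)$ elements. We ignore the finitely many non-hyperbolic traces. The image $\Phi$ of $A^\times\cap V$ in $\mathrm{PGL}(2,\mathbb C)$ is a lattice, and it acts on $\Gamma_n^*$ by conjugation. For $t\in\operatorname{tr}\Gamma_n^*$ put

$$m(t)=\int_{\Phi\backslash\mathfrak H_3}\#\{\gamma\in\Gamma_n^*\mid\operatorname{tr}\gamma=t,\ z\in\mathcal T_\gamma\}\,dz=\sum_{[\gamma]}\operatorname{Vol}(\Phi_\gamma\backslash\mathcal T_\gamma). \tag{12}$$

Here $\mathcal T_\gamma$ is the tube of radius one about the axis of $\gamma$, the sum runs over the $\Phi$-classes of trace $t$, and $\Phi_\gamma$ is the stabilizer. Assume $L=L_t\ne K$.

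*Step 1: there are $\gg h_L$ classes.* Fix $\gamma_0\in\Gamma^*_n$ of trace $t$, and identify $L$ with $K[\gamma_0]$. By (6) the group $J=\hat L^\times\cap A^\times V$ has bounded index in $\hat L^\times$. For $y=gb\in J$, with $g\in A^\times$ and $b\in V$, the element $g^{-1}\gamma_0g=b\gamma_0b^{-1}$ lies in $\Gamma_n^*$.

If $y$ and $y'=g'b'$ give the same class, then $g\in L^\times g'(A^\times\cap V)$. It follows that $y\in L^\times y'(V\cap\hat L^\times)$. The compact group $V\cap\hat L^\times$ consists of units, so $y$ and $y'$ define the same ideal class. As the image of $J$ has bounded index in the class group, the claim follows.

*Step 2: each class contributes $\gg R_L$.* The elements of $\Phi_\gamma$ come from units $\theta$ of $K[\gamma]\simeq L$. Such a unit acts along the axis with multiplier $\eta=\theta/\theta'$, where $\theta'$ is its conjugate over $K$. The unit $\eta$ has relative norm one, and it has modulus one above the real places of $K$.

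If $|\eta|=1$, then $\eta$ is one of the $O(1)$ roots of unity in $L$. Otherwise $\eta$ and the units of $K$ generate a subgroup of finite index in the unit group of $L$, which has rank $d-1$. Hadamard's inequality then gives $R_L\ll|\log|\eta||$. The right side is the translation length, and the claim follows.

*Step 3.* We have shown $m(t)\gg h_LR_L$. Put $R=\log x+3$. If $\operatorname{tr}\gamma\in Z(x)$ and $z\in\mathcal T_\gamma$, then $\operatorname{dist}(z,\gamma z)\le R$. Therefore

$$\sum_{t\in Z(x)\cap\operatorname{tr}E_n}m(t)\le\int_{\Phi\backslash\mathfrak H_3}\#\{\gamma\in E_n\text{ hyperbolic}\mid\operatorname{dist}(z,\gamma z)\le R\}\,dz.$$

The integrand is uniformly $O(x^2)$ by lemma 1 for $\Gamma^*$, and it is pointwise $o(x^2)$ by corollary 1. By dominated convergence the integral is $o(x^2)$. By lemma 6, all but $\epsilon x$ terms on the left are $\gg_\epsilon x$. So there are at most $\epsilon x+o(x)$ terms, for every $\epsilon>0$. $\square$

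**Theorem 4** *For every arithmetic Kleinian group $\Gamma$,*

$$\mathcal N^c(l)=\frac{2^{2d-4}\pi}{|D_K|^{1/2}}\,\delta(\Gamma)\,\mathrm e^l+o(\mathrm e^l),\qquad l\to\infty. \tag{13}$$

*For a congruence group the remainder is $O(\mathrm e^{l(1-1/d)})$.*

PROOF: A non-zero value of $t^2/n$ determines the square class of $n$, and then determines $t$ up to sign. By (4), the complex lengths thus correspond bijectively to the pairs $(n,\pm t)$ with $t\in\operatorname{tr}\Gamma_n$ hyperbolic. Apply lemma 3 and theorem 3 with $x=\mathrm e^l\pm3$. $\square$

## VI Counting distinct real lengths. Multiplicities

We now have to decide when two complex lengths have the same real part. A bar denotes complex conjugation. Let $\mathcal U$ be the set of $u\in\mathbb C$ with $|u|>1$ such that $u+u^{-1}$ lies in $\mathfrak o$ and is mapped into $[-2,2]$ by $\phi_3,\dots,\phi_d$. It consists of algebraic units, and it contains $\mathrm e^\ell$ for every complex length $\ell$ of $\Gamma$.

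Each $u\in\mathcal U$ defines a character $\chi_u$ of the absolute Galois group of $K$, with values $\pm1$, by $\sigma u=u^{\chi_u(\sigma)}$. The Galois theory of the products $u\bar u$ is also exploited in [23].

**Lemma 7** *Let $u,u'\in\mathcal U$ with $|u|=|u'|$. Then $u'=\zeta u$, or else $\overline K=K$ and $u'=\zeta\bar u$, where $\zeta$ is a root of unity. Moreover $\zeta$ can be chosen so that $\zeta=\pm1$ or $K(u')=K(\zeta)$.*

PROOF: *Step 1.* Suppose $\chi_u=\chi_{u'}$. Then every conjugate of the unit $\zeta=u'/u$ has modulus one, so $\zeta$ is a root of unity by Kronecker's theorem. Also $\sigma\zeta=\zeta^{\chi_{u'}(\sigma)}$, which gives $K(\zeta)=K(u')$ unless $\zeta=\pm1$.

*Step 2.* Let $\overline K=K$, so that $\bar u,\bar u'\in\mathcal U$. Apply $\sigma$ to $u\bar u=u'\bar u'$ and take absolute values. This gives $\chi_u+\chi_{\bar u}=\chi_{u'}+\chi_{\bar u'}$. By linear independence of characters, $\chi_{u'}$ equals $\chi_u$ or $\chi_{\bar u}$, and step 1 applies.

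*Step 3.* Let $\overline K\ne K$, and let $\sigma$ be the identity on $K$ but not on $\overline K$. The embedding $a\mapsto\sigma(\bar a)$ of $K$ is neither complex conjugation nor the identity, so it is real. Hence $|\sigma\bar u|=|\sigma\bar u'|=1$, and $u\bar u=u'\bar u'$ gives $\chi_u(\sigma)=\chi_{u'}(\sigma)$. These $\sigma$ form the complement of a proper subgroup, so they generate the Galois group. Thus $\chi_u=\chi_{u'}$, and step 1 applies again. $\square$

If $\overline K=K$, complex conjugation acts on $\hat K$. Define

$$\delta^r(\Gamma)=\begin{cases}\delta(\Gamma),&\text{if }\overline K\ne K,\\[1mm] \displaystyle\frac12\sum_n|\mathrm Nn|^{1/2}\,\mu\big(T_n\cup\overline{T_{\bar n}}\big),&\text{if }\overline K=K.\end{cases} \tag{14}$$

Then $\frac12\delta(\Gamma)\le\delta^r(\Gamma)\le\delta(\Gamma)$ and $\delta^r(\Gamma)=\delta^r(\Gamma^*)$. The following is our main theorem.

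**Theorem 5** *For every arithmetic Kleinian group $\Gamma$, the number of distinct real lengths of closed geodesics satisfies*

$$\mathcal N^r(l)=\frac{2^{2d-4}\pi}{|D_K|^{1/2}}\,\delta^r(\Gamma)\,\mathrm e^l+o(\mathrm e^l),\qquad l\to\infty, \tag{15}$$

*with $\delta^r(\Gamma)>0$. For a congruence group the remainder is $O(\mathrm e^{l(1-1/d)})$.*

PROOF: Let $W$ be the set of numbers $u=\mathrm e^\ell$ counted by $\mathcal N^c(l)$. Suppose $u,u'\in W$ have the same modulus and belong to the pairs $(n,t)$ and $(n',t')$. By (4), $K(u')=K(\sqrt{t'^2-4n'})$.

If $\zeta\ne\pm1$ in lemma 7, this field is one of finitely many fields $K(\zeta)$. If $\zeta=-1$, then $t'^2/n'-4$ equals $-t^2/n$ or its complex conjugate, so the field is $K(\sqrt{-nn'})$ or $K(\sqrt{-\bar nn'})$. By lemma 4, the case $\zeta\ne1$ therefore occurs for only $O(l)$ elements $u'\in W$.

If $\overline K\ne K$, we conclude that $\mathcal N^r(l)=\mathcal N^c(l)+O(l)$, and theorem 4 applies. If $\overline K=K$, we conclude that

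$$\mathcal N^r(l)=\tfrac12\#(W\cup\overline W)+\tfrac12\#(W\cap\mathbb R)+O(l).$$

For real $u$, the number $t/\sqrt n$ is real or purely imaginary. The points of $Z(x)$ are uniformly separated in $\mathbb C$, since their differences are non-zero integers with bounded real conjugates. So $\#(W\cap\mathbb R)=O(\mathrm e^{l/2})$.

Finally, $W\cup\overline W$ corresponds to the pairs $(n,\pm t)$ with $t\in\operatorname{tr}\Gamma_n\cup\overline{\operatorname{tr}\Gamma_{\bar n}}$. These are counted by theorem 3, for $n$ and $\bar n$, and by lemma 3, for the tame set $T_n\cup\overline{T_{\bar n}}$. $\square$

By (1) and (15), the mean multiplicity in a window of fixed half-width $h$ is

$$\frac{\mathcal N(l+h)-\mathcal N(l-h)}{\mathcal N^r(l+h)-\mathcal N^r(l-h)}\sim c\,\cosh(h)\,\frac{\mathrm e^l}{l}, \tag{16}$$

with $c$ as in (3). Letting $h$ tend to zero sufficiently slowly gives the law for $\langle g(l)\rangle$ stated there.

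REMARKS: Multiple traversals account for only $O(\mathrm e^{l/2})$ lengths, so (15) also holds for primitive geodesics.

Suppose the lattice contains orientation-reversing elements. The square of a glide reflection of length at most $l$ has real $u\le\mathrm e^{2l}$, so such elements contribute $O(\mathrm e^l)$ lengths. Together with theorem 5 for the orientation-preserving subgroup, this gives $\mathcal N^r(l)\asymp\mathrm e^l$.

## VII Examples

We begin with $\Gamma=\mathcal O^1/\{\pm1\}$ for a maximal order $\mathcal O$. At an unramified prime every element of $\mathfrak o_v$ is a trace. At a ramified prime $\mathcal O_v^1=A_v^1$, and the missing traces are the numbers $\lambda+\lambda^{-1}$ with $\lambda\in\mathfrak o_v^\times$, $\lambda\ne\pm1$. This parametrization is two-to-one with Jacobian $|\lambda^2-1|_v$. Hence

$$\delta(\Gamma)=\prod_{v\text{ ramified}}\delta_v,\qquad\delta_v=1-\frac12\int_{\mathfrak o_v^\times}|\lambda^2-1|_v\,d\lambda<1. \tag{17}$$

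For odd $q=\mathrm Nv$ the integral equals $(q-3)/q+2/(q(q+1))$, so that

$$\delta_v=\frac{q^2+4q+1}{2q(q+1)}\le\frac{11}{12}. \tag{18}$$

**Corollary 2** *For the norm one group $\Gamma$ of any order with trace ideal $\mathfrak a$, the number of gaps in (2) is*

$$\mathcal G(x)=\kappa x+O(x^{1-1/d}),\qquad\kappa=2^{2d-3}\pi\Big(\frac1{|D_{\mathfrak a}|^{1/2}}-\frac{\delta(\Gamma)}{|D_K|^{1/2}}\Big).$$

*For a maximal order the proportion of gaps is $1-\prod\delta_v$. It vanishes if and only if no finite prime ramifies in $A$. Over every field $K$ it comes arbitrarily close to one as $A$ varies.*

PROOF: Subtract the number of traces, given by lemma 3 and theorem 3, from (10) with $\mathfrak m=\mathfrak a$. For a maximal order $\mathfrak a=\mathfrak o$, and (17) and (18) apply. $\square$

Thus the asymptotic law in conjecture 1 of [5] is true, while the smallness of $\kappa$ fails in general.

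The tetrahedral group $T_2^+$ of [5] belongs to a maximal order in the algebra $(-1,-3)$ over $K=\mathbb Q\big(\sqrt{3-2\sqrt5}\big)$, where $D_K=-275$. The only finite prime ramified in the rational algebra $(-1,-3)$ is $3$, which is inert in $\mathbb Q(\sqrt5)$. So $A$ has no finite ramification, $\delta^r=\frac12$, and

$$\mathcal N^r(l)=\frac{8\pi}{\sqrt{275}}\,\mathrm e^l+O(\mathrm e^{3l/4}).$$

Next let $K$ be the cubic field of discriminant $-23$, and let $A$ be ramified at the real place and at the prime of norm $5$. Here $\overline K\ne K$, so (2) does not apply. For a maximal order $\delta^r=\frac{23}{30}$, and

$$\mathcal N^r(l)=\frac{2\pi\sqrt{23}}{15}\,\mathrm e^l+O(\mathrm e^{2l/3}).$$

The limit of $\mathcal N^r/\mathcal N^c$ need not be $\frac12$ or $1$. For a maximal order in the algebra over $\mathbb Q(\mathrm i)$ ramified at $3$ and $2+\mathrm i$, formula (14) gives the limit $1-\frac12\cdot\frac{23}{30}=\frac{37}{60}$.

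Our last example shows that the bound $O(\log x)$ of theorem 3 does not extend to non-congruence groups. It is a reciprocity obstruction, in the spirit of [24]. Let $\Gamma(8)$ be the principal congruence subgroup of level $8$ in $\mathrm{SL}(2,\mathbb Z[\mathrm i])$. By Kubota's theorem [25], the quadratic residue symbol

$$\xi\begin{pmatrix}a&b\\c&a'\end{pmatrix}=\Big(\frac c{a'}\Big)\qquad(\xi=1\text{ if }c=0)$$

is a character of $\Gamma(8)$ whose kernel contains no congruence subgroup. Put

$$\Delta=\{\gamma\in\Gamma(8)\mid\gamma\equiv\xi(\gamma)\cdot1\bmod3\},$$

and let $\Gamma$ be its image in $\mathrm{PSL}(2,\mathbb C)$.

**Lemma 8** *If $m\in\mathbb Z[\mathrm i]$ and $m\equiv18\bmod48$, then $t=m^2-2$ is admissible for $\Gamma$ but is not a trace. Hence there are $\gg x^{1/2}$ exceptions in theorem 3.*

PROOF: The non-congruence group $\Delta$ has index two in the congruence group $\{\gamma\in\Gamma(8)\mid\gamma\equiv\pm1\bmod3\}$, so both have the same adelic closure. We have $t\equiv2\bmod64$ and $t\equiv-2\bmod9$. The local matrices $\pm\left(\begin{smallmatrix}1+M^2j&Mj\\M&1\end{smallmatrix}\right)$, with $M=8$ and $M=3$, then show that $t$ is admissible.

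Elements of $-\Delta$ have trace $\equiv-2\bmod8$, so suppose $\gamma\in\Delta$ has trace $t$. We claim $\xi(\gamma)=1$, and may assume $c\ne0$. From $aa'\equiv1\bmod c$ we get $a'm^2\equiv(a'+1)^2\bmod c$. As $-1$ is a square, $a'$ is a square at every odd prime dividing $c$. It is also a square at $1+\mathrm i$, since $a'\equiv1\bmod8$. Hilbert reciprocity gives

$$\xi(\gamma)=\prod_{v\mid a'}(c,a')_v=\prod_{v\nmid a'}(c,a')_v=1.$$

Thus $\gamma\equiv1\bmod3$, which contradicts $t\equiv-2\bmod3$. $\square$

## VIII Remarks on the two-dimensional case

Now let $K$ be totally real, and let $A$ be split at the identity embedding and ramified at $\phi_2,\dots,\phi_d$. Then $A^\times$ acts on the hyperbolic plane through $\mathrm{PGL}(2,\mathbb R)$. For an arithmetic Fuchsian group $\Gamma\subset\mathrm{PSL}(2,\mathbb R)$ define $\delta(\Gamma)$ by (7).

**Theorem 6** *For every arithmetic Fuchsian group $\Gamma$, almost every admissible number is a trace, and*

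$$\mathcal N^r(l)\sim\frac{2^{2d-2}}{|D_K|^{1/2}}\,\delta(\Gamma)\,\mathrm e^{l/2},\qquad l\to\infty. \tag{19}$$

PROOF: Section III, lemma 2 and theorem 2 use only that $A$ splits at one infinite place. In (5), lemma 1 and corollary 1, the growth rate $\mathrm e^{2R}$ becomes $\mathrm e^R$. In the proof of lemma 1 each $k$ now belongs to $O(\mathrm e^{r+k/2})$ elements, and the final sum is $\sum\mathrm e^{R-(k+k')/2}\ll\mathrm e^R$.

In the definition of $Z(x)$ take $|t|\le\sqrt n\,x$ and $j=2,\dots,d$. Then (10) holds with $c_n=2^{2d-1}|\mathrm Nn|^{1/2}|D_K|^{-1/2}$, and $|\mathrm N(t^2-4n)|$ is again typically of size $x^2$. Lemmata 3 to 6 keep their proofs, except that for $d=1$ the remainder in lemma 3 is a power of $\log x$.

In theorem 3 the unit ranks of $L$ and $K$ still differ by one. We take $R=2\log x+3$, so that the integral is again $o(x^2)$. Finally, the real lengths correspond bijectively to the pairs $(n,\pm t)$, with $x=2\cosh(l/2)$. $\square$

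Bolte [4] proposed that the counting functions of commensurable groups are related through their indices, and Marklof [5] gave a counterexample. Theorem 6 supplies the correct relation: for commensurable arithmetic Fuchsian groups, $\mathcal N^r(l;\Gamma)/\mathcal N^r(l;\Gamma')$ tends to $\delta(\Gamma)/\delta(\Gamma')$. Formulae (17) and (18) are unchanged, so conjecture 2 of [5] has the same answer as conjecture 1.
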